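\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}

\title{Metric Testing and Repair without Bounded Aspect Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every pseudometric nearest to a given distance matrix in the $\ell_1$ norm changes at most $10.5$ times as many entries as a sparsest repair does. This gives the first constant-factor approximation for metric violation distance, for which the best known ratio was logarithmic. The same theorem shows that general metrics are completion stable: a partial matrix with $h$ holes and no violated triangle can be completed after at most $8h$ edits, whatever the range of its entries.

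As a consequence, we determine the nonadaptive query complexity of testing general metrics up to an absolute constant, in every proximity regime. Tan and Teske obtained this bound for entries in a fixed interval $[1,C]$. We also strengthen their adaptive lower bound by a factor of $\epsilon^{-3/4}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $D$ be a symmetric $n\times n$ matrix with nonnegative entries and zero diagonal. Let $\OPT(D)$ be the least number of unordered pairs whose values must change for all triangle inequalities to hold. Two problems are built on this quantity. \emph{Metric repair}, or \emph{metric violation distance}, asks for a repair of nearly this size~\cite{GJ,FRV}. \emph{Metric testing} asks us to read few entries and distinguish a metric from a matrix that is \emph{$\epsilon$-far}, meaning that it needs more than $\epsilon n^2/2$ changes~\cite{PR,BKW}.

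Tan and Teske~\cite{TT} characterized constant-query one-sided testability of metric families by two properties, packing amplification and completion stability. General metrics fail the first. Whether they satisfy the second is the one undecided entry of their classification. They proved completion stability for entries in $[1,C]$, with a constant of order $(\lceil C\rceil+1)!$. Their sharp bound on nonadaptive testing inherits both the restriction and the constant.

Repair and testing meet the same obstacle. Erase a set of entries that hits every violated triangle. What remains may still contain long cycles in which one edge exceeds the sum of the others, and each such cycle forces a further edit. On $[1,C]$ these cycles have at most $\lceil C\rceil$ edges, but in general they can have any length. This leads to the question:

\begin{center}
\emph{Do the violated triangles determine $\OPT(D)$ up to an absolute constant?}
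\end{center}

We show that they do. Moreover, a repair of the right size is found by the classical $\ell_1$ metric nearness linear program~\cite{BDST}, with no rounding.

\subsection{Our results}

A \emph{partial matrix} $A$ may leave some pairs unspecified; these are its \emph{holes}. A pseudometric $B$ is \emph{$\ell_1$-nearest} to $A$ if it minimizes $\sum_e|B_e-A_e|$, summed over the specified pairs. Let $\nu(A)$ be the largest number of edge-disjoint, fully specified, violated triangles. Let $\tau^*(A)$ be the least total weight of a fractional cover of all such triangles by pairs.

\begin{theorem}[Sparsity of $\ell_1$-nearest metrics]\label{thm:main}
Let $A$ be a partial matrix with $h$ holes. Every pseudometric $\ell_1$-nearest to $A$ differs from $A$ on at most
$$8h+\tfrac{21}{2}\,\tau^*(A)$$
specified pairs.
\end{theorem}

\paragraph{Completion and repair.}
The cases $\tau^*=0$ and $h=0$ give the first two statements below, and the third follows from the first.

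\begin{theorem}\label{thm:repair}
The following hold with no restriction on the range of the entries.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Completion stability:} A partial matrix with $h$ holes and no violated triangle can be completed to a pseudometric by changing at most $8h$ specified pairs.
\item \emph{Approximation:} Metric violation distance has a deterministic polynomial-time $10.5$-approximation.
\item \emph{Triangle packing:} Every complete matrix $D$ satisfies $\nu(D)\le\OPT(D)\le27\,\nu(D)$.
\end{enumerate}
\end{theorem}

\paragraph{Quantitative testing bounds.}
Following~\cite{TT}, put
$$
F(n,\epsilon)=
\begin{cases}
n^2, & 0<\epsilon\le n^{-2},\\
n/\sqrt{\epsilon}, & n^{-2}<\epsilon\le n^{-1},\\
\sqrt n/\epsilon, & n^{-1}<\epsilon\le n^{-1/2},\\
(n/\epsilon)^{2/3}, & n^{-1/2}<\epsilon\le 1.
\end{cases}
$$

\begin{theorem}\label{thm:testing}
Consider $\epsilon$-testing of metrics, or of pseudometrics, on arbitrary nonnegative symmetric inputs. Let $n$ be sufficiently large and $0<\epsilon\le1/80$. All implied constants below are absolute.
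\begin{enumerate}[label=(\arabic*)]
\item \emph{Nonadaptive complexity:} The one-sided and the two-sided nonadaptive query complexities are both $\Theta(F(n,\epsilon))$.
\item \emph{Adaptive lower bound:} If $\epsilon\ge n^{-2}$, every adaptive two-sided tester makes
$$\Omega\!\left(\epsilon^{-3/4}\sqrt{\frac{n}{\log(2+\epsilon n^2)}}\right)$$
queries, even on inputs with entries in $[1,3]$.
\end{enumerate}
\end{theorem}

In part (1) the upper bound is new, and the matching lower bound is that of~\cite{TT}. We do not determine the adaptive complexity. At constant $\epsilon$ it remains between $\sqrt{n/\log n}$ and $n^{2/3}$. Table~\ref{tab} compares our bounds with earlier ones.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}
\hline
 & Previous work & This paper\\
\hline
Edits to fill $h$ holes & $O((\lceil C\rceil+1)!\,h)$ on $[1,C]$ \cite{TT} & $8h$, any range\\
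Approximation ratio & $O(\log n)$ \cite{CFLM}, $O(\log\OPT)$ \cite{BLL} & $10.5$\\
Nonadaptive tester & $O(n^{2/3}\epsilon^{-4/3})$ \cite{BKW}, $O_C(F)$ on $[1,C]$ \cite{TT} & $O(F)$, any range\\
Adaptive lower bound & $\Omega(\sqrt{n/\log n})$ \cite{TT} & $\Omega(\epsilon^{-3/4}\sqrt{n/\log n})$\\
\hline
\end{tabular}
\caption{Bounds for general metrics. The last row assumes $\epsilon\ge n^{-2}$.}
\label{tab}
\end{table}

\paragraph{The method.}
A dual solution of the $\ell_1$ program is a vector $z$ with entries in $[-1,1]$, and $|z_e|=1$ on every changed pair. It therefore suffices to find one with small $\|z\|_2^2$. The vector $z$ is a nonnegative combination of tight triangle inequalities, usually in many ways. The combination of maximum entropy is balanced under flipping the diagonal of a quadrilateral. This balance implies that only a limited amount of weight can cancel on the pairs (Lemma~\ref{lem:load}). A charging argument then bounds $\|z\|_2^2$ in terms of the holes and the violated triangles.

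\subsection{Related work, and comparison with our results}

Metric nearness in $\ell_p$ norms was formulated by Brickell, Dhillon, Sra, and Tropp~\cite{BDST}. The sparse version is due to Gilbert and Jain~\cite{GJ} and to Fan, Raichel, and Van Buskirk~\cite{FRV}. The latter gave an $O(\OPT^{1/3})$-approximation and showed that the problem is at least as hard to approximate as vertex cover. Cohen-Addad, Fan, Lee, and de Mesmay~\cite{CFLM} obtained an $O(\log n)$-approximation by random pivoting, and a constant factor for ultrametrics. Bandyapadhyay et al.~\cite{BLL} improved the ratio to $O(\log\OPT)$ and recorded the existence of a constant-factor approximation as open; see also the recent account in~\cite{BDMN}. Minimizing the $\ell_1$ error has been used as a heuristic for sparse repair~\cite{GJ,EG}. Theorem~\ref{thm:main} gives this heuristic a worst-case guarantee on complete inputs.

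Metric testing began with Parnas and Ron~\cite{PR}, and Bao, Kannan, and Waingarten~\cite{BKW} gave the first tester for general metrics. The pivot analysis of~\cite{CFLM} compares with a fractional packing of violated triangles. Combined with the sampling lemma of~\cite{TT}, it yields a tester with $O(F(n,\epsilon/\log n))$ queries on any range. Theorem~\ref{thm:testing} removes this logarithm as well.

The closest precursor of our proof is~\cite[Lemmas~5.12 and~5.14]{TT}. There, nonmetric cycles of one fixed length are packed by a linear program and recombined by maximizing entropy. The lengths are treated one after another, which produces the factorial constant. We take from that work the idea of maximizing entropy over dual solutions. We apply it to triangles instead of cycles, and this treats all lengths at once.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:completion} deduces Theorem~\ref{thm:repair}. Section~\ref{sec:testing} proves Theorem~\ref{thm:testing}.

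\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge3$ and all input values are nonnegative.

\subsection*{Matrices and testers}

A \emph{pseudometric} is a symmetric nonnegative matrix with zero diagonal that satisfies the triangle inequalities. A \emph{metric} also has positive off-diagonal entries. A triangle of a partial matrix is \emph{violated} if all three sides are specified and one exceeds the sum of the other two. A \emph{fractional cover} gives each specified pair a weight in $[0,1]$ so that each violated triangle has total weight at least $1$. The pairs changed by any repair form such a cover, so
\begin{equation}\label{eq:weak}
\nu(D)\le\tau^*(D)\le\OPT(D).
\end{equation}

An \emph{$\epsilon$-tester} for metrics accepts each metric with probability at least $2/3$. It rejects with probability at least $2/3$ each input that differs from every metric on more than $\epsilon n^2/2$ unordered pairs. Testers for pseudometrics are defined in the same way. A tester is \emph{one-sided} if it always accepts valid inputs, and \emph{nonadaptive} if its queries do not depend on earlier answers.

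\subsection*{Directed distances}

Our main argument does not use symmetry, and it is easier to write with ordered pairs. Let $E$ be the set of ordered pairs $ij$ of distinct elements of $[n]$. Inner products and the norm $\|\cdot\|$ are the Euclidean ones on $\mathbb R^E$, and $\one_e$ is a coordinate vector. A \emph{triple} $ijk$ consists of three distinct elements in order. Its \emph{short sides} are $ij$ and $jk$, and its \emph{long side} is $ik$. Put
$$\partial(ijk)=\one_{ij}+\one_{jk}-\one_{ik}\in\mathbb R^E.$$
A \emph{quasimetric} is a vector $d\in\mathbb R_{\ge0}^E$ with $\ip{d}{\partial T}\ge0$ for every triple $T$. The triple $T$ is \emph{tight} for $d$ if equality holds. We call $d$ \emph{positive} if all its entries are positive.

\begin{lemma}[Clipping]\label{lem:clip}
Let $d$ be a quasimetric and $0\le a\le b$. Replacing each $d_e$ by $\min\{b,\max\{a,d_e\}\}$ gives a quasimetric.
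\end{lemma}

\begin{proof}
The map $t\mapsto\min\{b,\max\{a,t\}\}$ is nondecreasing and subadditive on $[0,\infty)$.
\end{proof}

\section{Sparsity of nearest metrics: Proof of Theorem~\ref{thm:main}}\label{sec:main}

We prove a directed version of the theorem. We first establish an inequality for combinations of tight triples (Lemma~\ref{lem:load}). We then construct a dual vector by smoothing the objective (Lemma~\ref{lem:dual}) and bound its norm (Proposition~\ref{prop:norm}). Letting the smoothing vanish completes the proof.

Fix a set $H\subseteq E$ of holes and values $w_e\ge0$ for $e\in E\setminus H$. A triple $ijk$ is \emph{violated} if none of its sides is a hole and $w_{ik}>w_{ij}+w_{jk}$. Fix also weights $x_e\in[0,1]$, for $e\notin H$, whose sum over the three sides of each violated triple is at least $1$.

\begin{theorem}[Directed sparsity]\label{thm:directed}
Every quasimetric $d^*$ minimizing $\sum_{e\notin H}|d^*_e-w_e|$ satisfies
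$$|\{e\notin H:d^*_e\ne w_e\}|\le 8|H|+\frac{21}{2}\sum_{e\notin H}x_e.$$
\end{theorem}

\subsection{Entropy and diagonal flips}

In this subsection $d$ is a positive quasimetric. A \emph{tight decomposition} of $z\in\mathbb R^E$ is an expression $z=\sum_T\lambda_T\,\partial T$ in which all $\lambda_T\ge0$, and $\lambda_T=0$ unless $T$ is tight for $d$.

Call a sequence $ijkl$ of four distinct elements \emph{geodesic} if $d_{il}=d_{ij}+d_{jk}+d_{kl}$. We need three facts.
\begin{enumerate}[label=(G\arabic*)]
\item If $ijkl$ is geodesic, then $ijk$, $ikl$, $ijl$, and $jkl$ are tight.
\item If $ijk$ and $ikl$ are tight, or if $ijl$ and $jkl$ are tight, then $ijkl$ is geodesic.
\item If $ijkl$ is geodesic, then none of $ijlk$, $jikl$, and $ikjl$ is geodesic.
\end{enumerate}
Fact (G1) follows from the triangle inequality. For (G2), add the two equalities. The four elements are distinct because $d_{ij}<d_{ik}<d_{il}$ in the first case and $d_{kl}<d_{jl}<d_{il}$ in the second. For (G3), a geodesic $ijkl$ has $d_{ik}<d_{il}$, $d_{jl}<d_{il}$, and $d_{ij}<d_{ik}$. Each listed reordering would reverse the corresponding inequality.

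\begin{lemma}[Flip identity]\label{lem:flip}
If $z$ has a tight decomposition, then it has one in which
\begin{equation}\label{eq:flip}
\lambda_{ijk}\lambda_{ikl}=\lambda_{ijl}\lambda_{jkl}\qquad\text{for every geodesic }ijkl.
\end{equation}
\end{lemma}

\begin{proof}
The coordinates of each $\partial T$ sum to $1$, so every tight decomposition has $\sum_T\lambda_T=\sum_ez_e$. The tight decompositions therefore form a nonempty compact set. Choose one that maximizes $-\sum_T\lambda_T\log\lambda_T$, with $0\log0=0$.

For a geodesic $ijkl$, write
\begin{equation}\label{eq:pqrs}
p=\lambda_{ijk},\qquad q=\lambda_{ikl},\qquad r=\lambda_{ijl},\qquad s=\lambda_{jkl}.
\end{equation}
All four triples are tight by (G1), and
$$\partial(ijk)+\partial(ikl)=\one_{ij}+\one_{jk}+\one_{kl}-\one_{il}=\partial(ijl)+\partial(jkl).$$
Suppose $pq>rs$, so that $p,q>0$. For small $\theta>0$, replacing $(p,q,r,s)$ by $(p-\theta,q-\theta,r+\theta,s+\theta)$ gives another tight decomposition of $z$. The entropy is continuous in $\theta$, and its derivative
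$$\log\frac{(p-\theta)(q-\theta)}{(r+\theta)(s+\theta)}$$
is positive for small $\theta>0$. This contradicts maximality. The case $pq<rs$ is symmetric.
\end{proof}

For a tight decomposition $\lambda$, define nonnegative vectors $R,L,M,S\in\mathbb R^E$ by
$$R_{ij}=\sum_k\lambda_{ijk},\qquad L_{jk}=\sum_i\lambda_{ijk},\qquad M_{ik}=\sum_j\lambda_{ijk},\qquad S=R+L.$$
Thus $S_e$ is the weight of the triples with $e$ as a short side, $M_e$ is the weight of those with $e$ as the long side, and $z=S-M$. The next lemma limits the cancellation in this difference.

\begin{lemma}[Load inequality]\label{lem:load}
A tight decomposition of $z$ that satisfies \eqref{eq:flip} has $\ip MS\le\frac12\|z\|^2$.
\end{lemma}

\begin{proof}
Let $\sum^{\rm g}$ denote summation over the geodesic sequences $ijkl$, with $p,q,r,s$ as in \eqref{eq:pqrs}. By (G1) and (G2),
$$\ip MR=\sum_{ik}\sum_{j,l}\lambda_{ijk}\lambda_{ikl}=\sum\nolimits^{\rm g}pq,\qquad
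\ip ML=\sum_{jl}\sum_{k,i}\lambda_{jkl}\lambda_{ijl}=\sum\nolimits^{\rm g}rs.$$
Since $pq=rs$ in every term, $\ip MS=2\sum^{\rm g}\sqrt{pqrs}$.

Next, expand four more inner products and discard nonnegative terms:
\begin{align*}
\|R\|^2&=\sum_{ij}\sum_{k,l}\lambda_{ijk}\lambda_{ijl}\ge2\sum\nolimits^{\rm g}pr,
&\|L\|^2&=\sum_{kl}\sum_{i,j}\lambda_{ikl}\lambda_{jkl}\ge2\sum\nolimits^{\rm g}qs,\\
\|M\|^2&=\sum_{il}\sum_{j,k}\lambda_{ijl}\lambda_{ikl}\ge2\sum\nolimits^{\rm g}qr,
&\ip LR&=\sum_{jk}\sum_{i,l}\lambda_{ijk}\lambda_{jkl}\ge\sum\nolimits^{\rm g}ps.
\end{align*}
The factors of $2$ come from (G3). In each of the three squared norms, the summand is symmetric in the two inner indices, and at most one order of these indices is geodesic.

Adding the bounds and applying the inequality of arithmetic and geometric means gives
$$\|S\|^2+\|M\|^2\ge2\sum\nolimits^{\rm g}(p+q)(r+s)\ge8\sum\nolimits^{\rm g}\sqrt{pqrs}=4\ip MS.$$
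Hence $\|z\|^2=\|S\|^2+\|M\|^2-2\ip MS\ge2\ip MS$.
\end{proof}

\subsection{A smoothed dual vector}

Fix $\eta>0$. For a quasimetric $d$, define
\begin{equation}\label{eq:z}
u_e=\frac{d_e-w_e}{\eta}-1,\quad z_e=\min\{1,\max\{-1,u_e\}\}\quad(e\notin H),\qquad z_e=0\quad(e\in H).
\end{equation}
The shift by $1$ serves to keep $d$ positive when $w$ has zero entries.

\begin{lemma}\label{lem:dual}
There is a positive quasimetric $d$ for which the vector $z$ in \eqref{eq:z} has a tight decomposition.
\end{lemma}

\begin{proof}
Let $\psi$ be Huber's loss~\cite{Huber}: $\psi(u)=u^2/2$ for $|u|\le1$, and $\psi(u)=|u|-1/2$ otherwise. The function $\Psi(d)=\eta\sum_{e\notin H}\psi(u_e)$ is continuously differentiable, and its gradient is $z$.

Let $W\ge0$ bound all the values $w_e$. Clipping $d$ to $[\eta,W+\eta]$ moves each specified entry toward $w_e+\eta$, so it does not increase $\Psi$. By Lemma~\ref{lem:clip} and compactness, $\Psi$ attains its minimum over all quasimetrics at some $d$ with entries in $[\eta,W+\eta]$.

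The constraints are linear, so the gradient at $d$ is a nonnegative combination of the normals of the active constraints. No nonnegativity constraint is active. The active normals are therefore the vectors $\partial T$ with $T$ tight.
\end{proof}

\begin{proposition}[Norm of the dual vector]\label{prop:norm}
The vector $z$ of Lemma~\ref{lem:dual} satisfies
$$\|z\|^2\le8|H|+\frac{21}{2}\sum_{e\notin H}x_e.$$
\end{proposition}

\begin{proof}
Choose a tight decomposition $\lambda$ as in Lemma~\ref{lem:flip}. Extend $x$ by setting $x_e=1$ on holes. Writing $[\,\cdot\,]$ for an indicator, define
$$\alpha_e=\max\{[z_e=-1],\ x_e(2+z_e)\},\qquad \beta_e=\max\{[z_e=1],\ x_e(2-z_e)\}.$$
We claim that every tight triple $ijk$ satisfies
\begin{equation}\label{eq:charge}
z_{ij}+z_{jk}-z_{ik}\le\alpha_{ij}+\alpha_{jk}+\beta_{ik}.
\end{equation}

\emph{Case 1: the triple is violated or has a hole as a side.} Then $x_{ij}+x_{jk}+x_{ik}\ge1$. The left side of \eqref{eq:charge} is at most each of the positive numbers $2+z_{ij}$, $2+z_{jk}$, and $2-z_{ik}$. It is therefore at most
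$$x_{ij}(2+z_{ij})+x_{jk}(2+z_{jk})+x_{ik}(2-z_{ik}),$$
which gives \eqref{eq:charge}.

\emph{Case 2: the triple is fully specified and not violated.} Suppose that $z_{ij}=-1$, or $z_{jk}=-1$, or $z_{ik}=1$. Then the left side of \eqref{eq:charge} is at most $1$ and the right side is at least $1$. Otherwise $z_{ij}\le u_{ij}$, $z_{jk}\le u_{jk}$, and $z_{ik}\ge u_{ik}$. Since the triple is tight, the left side is then at most
$$u_{ij}+u_{jk}-u_{ik}=\frac{w_{ik}-w_{ij}-w_{jk}}{\eta}-1<0.$$
This proves the claim.

Multiplying \eqref{eq:charge} by $\lambda_{ijk}$ and summing gives $\|z\|^2\le\ip\alpha S+\ip\beta M$. By Lemma~\ref{lem:load},
\begin{equation}\label{eq:sum}
\tfrac12\|z\|^2\le\|z\|^2-\ip MS\le\sum_{e\in E}c_e,\qquad\text{where}\quad c_e=\alpha_eS_e+\beta_eM_e-M_eS_e.
\end{equation}

It remains to bound each $c_e$, using only $M_e,S_e\ge0$ and $S_e-M_e=z_e$. Negating $z_e$ and exchanging $S_e$ with $M_e$ exchanges $\alpha_e$ with $\beta_e$ and preserves $c_e$. So we may assume $z_e=t\in[0,1]$. Write $M_e=y$ and $S_e=y+t$.

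If $t=1$, then $\alpha_e=3x_e$ and $\beta_e=1$, so
$$c_e=3x_e+3x_ey-y^2\le3x_e+\tfrac94x_e^2\le\tfrac{21}{4}x_e.$$
If $t<1$, then $\alpha_e=x_e(2+t)$ and $\beta_e=x_e(2-t)$. Using $x_e\le1$,
$$c_e=x_e(4y+2t+t^2)-y(y+t)\le x_e\bigl(2t+t^2+(4-t)y-y^2\bigr)\le x_e\bigl(4+\tfrac54t^2\bigr).$$
Thus $c_e\le\frac{21}{4}x_e$ for every pair. On a hole $t=0$, so $c_e\le4$. Substituting into \eqref{eq:sum} proves the proposition.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
For $\eta>0$, take $d$ and $z$ from Lemma~\ref{lem:dual}. Since $z$ has a tight decomposition, $\ip zd=0$ and $\ip z{d^*}\ge0$.

For every $e\notin H$ we have $z_e(d_e-w_e)\ge|d_e-w_e|-4\eta$. Indeed, if $|u_e|\ge1$ then $z_e(d_e-w_e)=|d_e-w_e|$, and otherwise $0<d_e-w_e<2\eta$. Since $z$ vanishes on $H$ and $d^*$ is optimal,
$$\sum_{e\notin H}z_e(d_e^*-w_e)\ge\sum_{e\notin H}z_e(d_e-w_e)\ge\sum_{e\notin H}|d_e-w_e|-4\eta n^2\ge\sum_{e\notin H}|d^*_e-w_e|-4\eta n^2.$$
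Let $K=\{e\notin H:d^*_e\ne w_e\}$. It follows that
$$\sum_{e\in K}(1-|z_e|)\,|d_e^*-w_e|\le4\eta n^2.$$
Every term is nonnegative, and $d^*$ does not depend on $\eta$. Hence $|z_e|\to1$ for each $e\in K$ as $\eta\to0$. Therefore $|K|\le\liminf_{\eta\to0}\|z\|^2$, and Proposition~\ref{prop:norm} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Regard $A$ and an optimal fractional cover as symmetric functions on ordered pairs. Averaging a quasimetric with its transpose gives a pseudometric, and by convexity it does not increase the $\ell_1$ distance to $A$. So an $\ell_1$-nearest pseudometric is also optimal among quasimetrics. Apply Theorem~\ref{thm:directed} with $|H|=2h$ and $\sum_{e\notin H}x_e=2\tau^*(A)$, and divide by two.
\end{proof}

\begin{remark}[The constants]
We do not claim that $8$ and $21/2$ are optimal, but they cannot be lowered below $2$ and $3$. For a four-cycle with sides $1,1,1,7$ and holes on both diagonals, the sides $2,2,2,6$ with diagonals $4$ are $\ell_1$-nearest. For a triangle with sides $1,1,5$, the sides $2,2,4$ are $\ell_1$-nearest.
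\end{remark}

\section{Completion stability and metric repair}\label{sec:completion}

We deduce Theorem~\ref{thm:repair} and then restate its first part in terms of the completion modulus of~\cite{TT}.

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
An $\ell_1$-nearest pseudometric is an optimal solution of a linear program with $O(n^2)$ variables and $O(n^3)$ constraints. It exists, and it can be found in polynomial time for rational input.

Part (1) is Theorem~\ref{thm:main} with $\tau^*=0$. For part (2), Theorem~\ref{thm:main} with $h=0$ and \eqref{eq:weak} show that this pseudometric changes at most $\frac{21}{2}\OPT(D)$ pairs.

The lower bound in part (3) is \eqref{eq:weak}. For the upper bound, erase the $3\nu(D)$ sides of a maximum edge-disjoint family of violated triangles. No violated triangle remains, so by part (1) a completion needs at most $24\nu(D)$ further edits.
\end{proof}

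Clipping a repair to the range of the specified entries creates no new disagreement. So by Lemma~\ref{lem:clip}, if those entries are positive or lie in $[1,C]$, the repair can be taken to have the same property.

Fix a set of allowed values. The \emph{completion modulus} $\Gamma(\theta)$ of~\cite{TT} is the supremum, over all $n$ and all partial matrices with at most $\theta n^2$ holes and no violated triangle, of $2/n^2$ times the number of specified pairs that a completion must change. Completion stability means that $\Gamma(\theta)\to0$ as $\theta\to0$.

\begin{corollary}[Linear completion stability]
On each of the value sets $[0,\infty)$, $(0,\infty)$, and $[1,C]$, the triangle inequality has $\Gamma(\theta)\le16\theta$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:repair}(1) and clip.
\end{proof}

The linear rate is optimal. For $C>3$, disjoint nonmetric four-cycles give $\Gamma(\theta)\ge\theta/(1+8\theta)$ on $[1,C]$ by~\cite[Proposition~5.9]{TT}, and the same example applies on the two unbounded value sets.

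\begin{remark}[Directed repair]
Theorem~\ref{thm:directed} also gives a $10.5$-approximation for repairing an asymmetric matrix to a quasimetric. This includes \emph{transitivity editing}, which asks for the fewest arc changes that make a digraph transitive. Put $w_{ij}=0$ on arcs and $w_{ij}=1$ elsewhere, so that every solution must change a side of each violated triple. The relation $\{ij:d^*_{ij}=0\}$ is transitive, and it agrees with the input wherever $d^*=w$.
\end{remark}

\section{Quantitative testing bounds}\label{sec:testing}

We obtain the nonadaptive tester by combining Theorem~\ref{thm:repair}(3) with vertex sampling. For the adaptive lower bound, we place many independent hard instances on disjoint sets of pairs.

\subsection{The nonadaptive complexity on an arbitrary range}

The following lemma is the second-moment argument of~\cite[Lemma~6.6 and Theorem~6.8]{TT}. We include a proof for completeness.

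\begin{lemma}\label{lem:sample}
For each integer $1\le m\le n^2$, there is a nonadaptive algorithm with $O(F(n,m/n^2))$ queries that finds a violated triangle with probability at least $2/3$ whenever $\nu(D)\ge m$.
\end{lemma}

\begin{proof}
Fix $m$ edge-disjoint violated triangles. Each vertex lies in at most $\Delta=\min\{m,n\}$ of them. In one trial, keep each vertex independently with probability $p$ and query all pairs of kept vertices. The number $X$ of fixed triangles that are kept has $\mathbb EX=mp^3$ and $\mathbb EX^2\le mp^3+3m\Delta p^5+m^2p^6$. By Cauchy--Schwarz,
$$\Pr[X>0]\ge\frac1\kappa,\qquad\text{where}\quad\kappa=1+\frac1{mp^3}+\frac{3\Delta}{mp}.$$
Run $\lceil3\kappa\rceil\le4\kappa$ independent trials. They all fail with probability at most $e^{-3}$, and the expected number of queries is at most
$$2n^2\left(p^2+\frac1{mp}+\frac{3\Delta p}{m}\right).$$
Take $p=m^{-1/2}$ if $m\le n$, take $p=n^{-1/2}$ if $n<m\le n^{3/2}$, and take $p=m^{-1/3}$ otherwise. In each case the expectation is at most $10F(n,m/n^2)$. Abort if the query set is more than ten times this large. By Markov's inequality, the total failure probability is at most $e^{-3}+1/10<1/3$.
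\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:testing}(1)]
The lower bound $\Omega(F(n,\epsilon))$ for nonadaptive two-sided testers of metrics and of pseudometrics, for large $n$ and $\epsilon\le1/80$, is~\cite[Theorem~6.12]{TT}. We give one-sided nonadaptive testers that match it.

If $\epsilon\le n^{-2}$, read the whole matrix. Assume now that $\epsilon>n^{-2}$. The function $F$ is nonincreasing in $\epsilon$, and $F(n,\epsilon/a)\le aF(n,\epsilon)$ for $a\ge1$.

An input $\epsilon$-far from the pseudometrics has $\nu(D)>\epsilon n^2/54$ by Theorem~\ref{thm:repair}(3). Apply Lemma~\ref{lem:sample} with $m=\lceil\epsilon n^2/54\rceil$, and reject if a violated triangle is found.

For metrics, run the pseudometric tester with proximity $\epsilon/2$. In addition, query $\lceil4/\epsilon\rceil=O(F(n,\epsilon))$ random pairs and reject if one of them is zero. Let $D$ be $\epsilon$-far from the metrics. If more than $\epsilon n^2/4$ of its pairs are zero, the additional queries find one with probability at least $1-e^{-2}$. Otherwise, take an optimal pseudometric repair and raise its off-diagonal zeros to a sufficiently small positive constant. By Lemma~\ref{lem:clip} the result is a metric, and new disagreements occur only at zeros of $D$. Hence $\OPT(D)>\epsilon n^2/4$, and the pseudometric tester rejects with probability at least $2/3$.
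\end{proof}

\subsection{A direct sum and the adaptive lower bound}

We start from the hard distributions at constant proximity. The next statement is what the proof of~\cite[Theorem~6.11]{TT} establishes for $C=3$.

\begin{lemma}[Tan and Teske]\label{lem:hard}
There are constants $c>0$ and $t_0\ge3$ with the following property. For every $t\ge t_0$, there are distributions $\mu_-$ and $\mu_+$ on $t$-point matrices with off-diagonal entries in $[1,3]$ such that:
\begin{enumerate}[label=(\arabic*)]
\item $\mu_-$ is supported on metrics, and $\mu_+$ on matrices with $\nu\ge t^2/80$;
\item for every adaptive algorithm with at most $c\sqrt{t/\log t}$ queries, the acceptance probabilities under $\mu_-$ and $\mu_+$ differ by less than $1/3$.
\end{enumerate}
\end{lemma}

To combine many instances, we use a quadratic potential of the kind introduced in~\cite[Lemma~4.10]{TT}.

\begin{lemma}[Edge-disjoint embedding]\label{lem:embed}
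Let $n\ge4st$. Any $t$-point matrices $D^{j,k}$, for $j,k\in[s]$, with off-diagonal entries in $[1,3]$ can be combined into an $n$-point matrix $D$ with off-diagonal entries in $[1,3]$ so that:
\begin{enumerate}[label=(\arabic*)]
\item each entry of $D$ is a fixed function of at most one entry of one $D^{j,k}$;
\item if every $D^{j,k}$ is a metric, then so is $D$;
\item $\nu(D)\ge\nu(D^{j,k})$ for all $j,k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take points $X_{i,u}$, $Y_{j,u}$, and $Z_{k,u}$ for $2\le i\le2s$, $j,k\in[s]$, and $u\in[t]$. Add further points to make $n$ in all. Put $b=50s^2$, and read $D^{j,k}$ as the zero matrix when $j$ or $k$ is outside $[s]$. Define
\begin{align*}
D(X_{i,u},Y_{j,v})&=b+i^2-2ij+\tfrac1{10}D^{j,\,i-j}_{uv},\\
D(Y_{j,v},Z_{k,w})&=b+(j+k)^2+\tfrac1{10}D^{j,k}_{vw},\\
D(X_{i,u},Z_{k,w})&=2b+2ik+\tfrac1{10}D^{i-k,\,k}_{uw},
\end{align*}
and give every other pair the value $3b/2$. Property (1) is immediate.

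The values in the first two lines lie in $[0.9b,1.1b]$, and those in the third lie in $[1.9b,2.1b]$. A violated triangle must therefore have an $XZ$ pair as its long side and a $Y$ point as its third vertex. The slack of such a triangle is
$$(i-j-k)^2+\tfrac1{10}\bigl(D^{j,\,i-j}_{uv}+D^{j,k}_{vw}-D^{i-k,\,k}_{uw}\bigr).$$
If $i\ne j+k$, this is at least $1-3/10>0$. If $i=j+k$, it equals $\frac1{10}(D^{j,k}_{uv}+D^{j,k}_{vw}-D^{j,k}_{uw})$. This proves (2).

A violated triangle $\{u,v,w\}$ of $D^{j,k}$ with long side $uw$ gives the violated triangle $\{X_{j+k,u},Y_{j,v},Z_{k,w}\}$ of $D$. Edge-disjoint triangles give edge-disjoint triangles, which proves (3). Finally, divide all entries by $0.9b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:testing}(2)]
For $1/1000<\epsilon\le1/80$, the bound follows from Lemma~\ref{lem:hard} with $t=n$ and \eqref{eq:weak}. Assume $n^{-2}\le\epsilon\le1/1000$, and set
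$$t=\max\{t_0,\lceil7\sqrt\epsilon\,n\rceil\},\qquad s=\lfloor n/(4t)\rfloor,\qquad q_0=c\sqrt{t/\log t}.$$
For large $n$ we have $s\ge1$, $t=\Theta(\sqrt\epsilon\,n)$, and $s=\Theta(\epsilon^{-1/2})$.

Repeating a tester a constant number of times reduces its error to $1/10$. Suppose that such a tester makes at most $s^2q_0/10$ queries. We use it to distinguish $\mu_-$ from $\mu_+$.

Given a $t$-point input $D_0$, choose $(j,k)\in[s]^2$ uniformly and set $D^{j,k}=D_0$. Draw the other $s^2-1$ matrices independently from $\mu_-$. Simulate the tester on the matrix $D$ of Lemma~\ref{lem:embed}, but stop and reject if it would need more than $q_0$ queries to $D_0$.

If $D_0\sim\mu_+$, then $\OPT(D)\ge\nu(D)\ge t^2/80>\epsilon n^2/2$. The simulation therefore accepts with probability at most $1/10$.

If $D_0\sim\mu_-$, then $D$ is a metric and is independent of $(j,k)$. By Lemma~\ref{lem:embed}(1), the unstopped tester makes at most $q_0/10$ queries to $D_0$ in expectation. So it is stopped with probability at most $1/10$, and the simulation accepts with probability at least $8/10$.

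This contradicts Lemma~\ref{lem:hard}(2). Hence every tester makes
$$\Omega(s^2q_0)=\Omega\!\left(\epsilon^{-3/4}\sqrt{n/\log(2+\epsilon n^2)}\right)$$
queries.
\end{proof}

\end{document}
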